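# Counting points on elliptic curves in almost quartic time, and on curves of genus $g$ with exponent $2g+2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that counts the points of any elliptic curve over $\mathbb F_q$ in time $O((\log q)^{4+\varepsilon})$, with no hypothesis. This improves the exponent 5 of Schoof's algorithm and attains the exponent predicted heuristically for the Schoof–Elkies–Atkin algorithm. For fixed $g\ge2$, we compute the zeta function of a curve of genus $g$, or of an abelian variety of dimension $g$, in expected time $O((\log q)^{2g+2+\varepsilon})$. In genus 2 this lowers the exponent from 8 to 6. As a tool, we solve polynomial systems in any fixed number of variables over a finite field in time almost linear in the Bézout number.

## 1. Introduction

Throughout, $k=\mathbb F_q$ has characteristic $p$ and is given as $\mathbb F_p[\omega]$ modulo an irreducible polynomial. We put $n=\log q$. Time means bit operations on a random access machine.

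### Previous results

**Elliptic curves.** Schoof's algorithm of 1985 [Sc85] computes $\#E(k)$ deterministically, in time $\tilde O(n^5)$ with fast arithmetic. To our knowledge this has remained the best proved worst-case bound in large characteristic, even for randomized algorithms.

The Schoof–Elkies–Atkin (SEA) algorithm [Sc95] is randomized and has heuristic cost $\tilde O(n^4)$. It needs modular polynomials, which can be computed unconditionally in quasi-linear time; see Kunzweiler and Robert [KR]. It also needs many small *Elkies primes*, those $\ell$ for which $E$ has a rational $\ell$-isogeny. Their existence is known only on average [SS14, SS15].

**Higher genus.** Pila [Pi] gave a polynomial-time algorithm in each fixed dimension, and Adleman and Huang [AH] improved its exponent. For hyperelliptic curves in large characteristic, Abelard, Gaudry and Spaenlehauer [AGS] obtained expected time $n^{cg}$ for an unspecified constant $c$.

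In genus 2 the standard bound is $\tilde O(n^8)$ [GaS]. Kieffer [Ki] obtains $\tilde O(n^7)$ for reductions of a fixed abelian surface over a number field, under a hypothesis on Elkies primes. The $p$-adic methods are faster in small characteristic, but for a single curve their cost is exponential in $\log p$; see [Ha].

**Polynomial systems.** Generic square systems over finite fields can be solved in time nearly quadratic in the number of solutions [HL21a]. Almost linear time was known in two variables [HL21b, Vi].

### New results

Let $\varepsilon>0$ be arbitrary.

**Theorem A.** *There is a deterministic algorithm that, given any elliptic curve $E$ over any finite field $\mathbb F_q$, computes $\#E(\mathbb F_q)$ in time $O((\log q)^{4+\varepsilon})$.*

**Theorem B.** *Fix a scheme $S$ of finite type over $\mathbb Z$ and an abelian scheme $\mathcal A\to S$ of relative dimension $g\ge2$. There is a Las Vegas algorithm that, given $\mathbb F_q$ and $s\in S(\mathbb F_q)$, computes the characteristic polynomial of Frobenius of $\mathcal A_s$ in expected time $O((\log q)^{2g+2+\varepsilon})$.*

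The family only fixes the input format. Taking relative Jacobians, Theorem B computes the zeta function of all hyperelliptic curves of genus $g$ and of all smooth plane curves of a fixed degree. More generally, it covers all smooth curves of genus $g$ given by equations of bounded degree in a fixed projective space. There is no condition on the characteristic or on the endomorphism ring.

A *parametrization* of a finite set $Z\subset\bar k^m$ consists of a squarefree $M\in k[T]$, elements $v_1,\dots,v_m\in k[T]/(M)$, and a linear form $u$ over $k$. We require that $\tau\mapsto(v_i(\tau))_i$ be a bijection from the roots of $M$ to $Z$, with inverse $u$. A solution of a system in $m$ variables is *simple* if the Jacobian matrix has rank $m$ there.

**Theorem C.** *Fix $m$ and $s$. There are a constant $c$ and a randomized algorithm with the following property. Let $f_1,\dots,f_s\in k[x_1,\dots,x_m]$ have degree at most $d$, with $d\ge2$ and $q\ge d^c$. Suppose their homogeneous parts of degree $d$ have no common zero in $\mathbb P^{m-1}(\bar k)$. In expected time $O((d^m\log q)^{1+\varepsilon})$, the algorithm returns a parametrization of a set of simple solutions. With probability at least $1/2$, this is the set of all simple solutions.*

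For smaller $q$ one works over an extension of degree $O(\log d)$. A generic square system has $d^m$ simple solutions, so in that case the output can be certified by counting.

These are asymptotic results. They rely on Kedlaya–Umans composition, and we make no claim of practicality.

### Method

Schoof-type algorithms raise to the $q$-th power in the algebra of functions on the $\ell$-torsion. This algebra has dimension $\ell^{2g}$, so the step costs about $n^{2g+3}$ in total over the primes $\ell=O(n)$. We exponentiate in algebras of dimension $O(\ell^{2g-1})$ instead, starting with the functions on the set of *lines* (subgroups of order $\ell$).

For elliptic curves, Atkin's method uses the order of Frobenius $\pi$ on the lines, which gives partial information on its trace $t$. We recover $t^2\bmod\ell$ exactly. The characteristic equation gives, on $E[\ell]$,
$$P-(t/q)\,\pi P=-q^{-1}\pi^2P. \tag{1}$$
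Put $C=\langle P\rangle$. If $C,\pi C,\pi^2C$ are distinct, then $(t/q)\pi P$ is the unique point of $\pi C$ with the same image as $P$ in $E/\pi^2C$. So the action of $\pi$ on lines determines the linear map $(t/q)\pi$. We compute this map, and read off its trace from the Weil pairing, in time almost linear in $\ell^2n$.

For $g\ge2$ the main additional obstacle is to compute the torsion points at all within the time bound. Theorem C removes it.

## 2. Tools

We write $O^*(X)$ to mean that for every $\varepsilon>0$ there is an algorithm of cost $O(X^{1+\varepsilon})$. Implied constants may depend on all fixed parameters.

We assume that $q$ exceeds a sufficiently large constant power of the degrees involved. In Theorems A and B these degrees are $n^{O(1)}$, so this excludes only finitely many $q$, which are treated by brute force. "With high probability" (w.h.p.) means with failure probability at most a fixed power of the degrees divided by $q$. Each such claim below follows from the Schwartz–Zippel lemma.

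We use standard quasi-linear algorithms [GG] for products, gcds, Chinese remaindering, univariate multipoint evaluation and interpolation, linear recurrences, and conversion from power sums to coefficients. We also use three published results.

* **(K1)** Fix $r$. Given $N$ points of $k^r$, consider the linear map that evaluates at these points a polynomial of degree less than $\rho$ in each variable. This map and its transpose can be applied deterministically in time $O^*((\rho^r+N)n)$ [KU, §4 and §7.2].
* **(K2)** Over any finite field $\mathbb F$, univariate modular composition in degree $N$ takes deterministic time $O^*(N\log\#\mathbb F)$ [KU, §7.1].
* **(K3)** A squarefree polynomial of degree $N$ over $k$, whose irreducible factors all have the same known degree, can be factored in expected time $O^*(Nn^2)$ ([GS] combined with (K2); see [KU, §8]).

A *Pham system* of degree $e$ is a tuple $G_1,\dots,G_m\in k[x_1,\dots,x_m]$ with $G_i=x_i^e+G_i^-$, where $G_i^-$ has total degree less than $e$. Its leading monomials are pairwise coprime, so it is a Gröbner basis. Hence the monomials with all exponents less than $e$ form a basis of $B=k[x]/(G)$. We call their linear combinations *reduced*. For $m=1$, $B$ is an arbitrary quotient $k[x]/(F)$.

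The next lemma is a case of van der Hoeven's relaxed division [Ho].

**Lemma 1.** *Fix $m$. Given $h$ of degree at most $\Delta$, where $\Delta\ge e$, one can compute $h=r+\sum b_iG_i$, with $r$ reduced and $\deg b_i\le\Delta-e$, in $\tilde O(\Delta^m)$ field operations. The algorithm is linear in $h$.*

*Proof.* Denote homogeneous components by superscripts. We must solve
$$r^{[j]}+\sum_i x_i^e\,b_i^{[j-e]}=h^{[j]}-\sum_i(b_iG_i^-)^{[j]}\qquad(j=\Delta,\dots,0).$$
The right side involves only components $b_i^{[j'-e]}$ with $j'>j$. Once it is known, assign each of its monomials to the first $i$ such that $x_i^e$ divides it, or to $r$ if there is no such $i$.

To process an interval of $w$ consecutive values of $j$, process its upper half, subtract the resulting contribution from the lower half, and process the lower half. The contribution involves at most $w$ consecutive components of each $b_i$ and each $G_i^-$. Index monomials by their total degree and their first $m-1$ exponents. Kronecker substitution then computes the contribution in $\tilde O(w\Delta^{m-1})$ operations. Summing over the recursion gives the bound. ∎

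The next lemma follows the argument of [KU]; compare [PS, Vi].

**Lemma 2.** *Fix $m$ and $s$, and let $b_1,\dots,b_s\in B$. Consider polynomials $f\in k[Y_1,\dots,Y_s]$ of degree less than $L$ in each variable. Each of the following takes deterministic time $O^*((e^m+L^s)n)$:*

1. *(composition) computing $f(b_1,\dots,b_s)$;*
2. *(power projection) given a linear form $\lambda:B\to k$, computing all $\lambda(b_1^{i_1}\cdots b_s^{i_s})$ with $0\le i_j<L$.*

*Proof.* Fix an integer $K$ and put $\rho=\lceil L^{1/K}\rceil$. Writing exponents in base $\rho$ gives $f=\tilde f\big((Y_i^{\rho^j})_{i\le s,\,j<K}\big)$, where $\tilde f$ has degree less than $\rho$ in each of its $sK$ variables. Compute the reduced representatives $b_{ij}$ of $b_i^{\rho^j}$.

The polynomial $\tilde f((b_{ij}))$ has degree less than $sK\rho e$ in each $x_i$. Evaluate the $b_{ij}$ on a grid of $(sK\rho e)^m$ points, and evaluate $\tilde f$ at the resulting tuples by (K1). Then interpolate and reduce by Lemma 1. The cost is $O^*((L^s+L^{m/K}e^m)n)$. Taking $K$ large proves part 1.

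Part 2 is the transpose of part 1. Reduction and interpolation are linear algorithms, so the transposition principle [BCS, Theorem 13.20] applies to them. The remaining step is transposed by (K1). ∎

We record a standard consequence [Sh]. For $b\in B$ and random $\lambda$, the sequence $(\lambda(b^i))_i$ has w.h.p. the same minimal polynomial as $b$, and $2\dim B$ terms determine it. So the minimal polynomial of $b$ is found w.h.p. in time $O^*(e^mn)$. If $b$ is a unit, one more composition gives $b^{-1}$, which can be checked.

## 3. Elliptic curves

Let $\pi$ be the Frobenius endomorphism of $E$ and $t$ its trace, so that $\#E(k)=q+1-t$. Let $\ell\ne p$ be an odd prime. Call a computation *cheap* if it is deterministic and takes time $O^*(\ell^2n)$.

**Proposition 3.** *One can compute $t^2\bmod\ell$ deterministically in time $O^*(\ell^2n+\ell n^2)$.*

### 3.1. The trace of a known map

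Let $X\subset E[\ell]\setminus\{0\}$ be nonempty and stable under $\pi$ and $-1$. Put
$$F_X=\prod_{P\in X/\pm}(x-x(P)),\qquad B_X=k[x]/(F_X).$$
Let $\tilde B_X=B_X\oplus B_Xy$ be obtained by adjoining $y$ subject to the Weierstrass equation. Then $\tilde B_X$ is the algebra of functions $v:X\to\bar k$ with $v(\pi P)=v(P)^q$, and $B_X$ consists of the even ones. For $X_0=E[\ell]\setminus\{0\}$, the polynomial $F_{X_0}$ is the monic division polynomial. It is cheap to compute by the usual recurrences.

Let $\sigma\in\mathrm{GL}(E[\ell])$ commute with $\pi$ and preserve $X$. We say that $\sigma$ is *known on $X$* if we have computed $x\circ\sigma\in B_X$ and $y\circ\sigma\in\tilde B_X$. In that case $v\mapsto v\circ\sigma$ is cheap, by Lemma 2.

**Lemma 4.** *If $\sigma$ is known on $X$, one can cheaply either compute $\operatorname{tr}\sigma\in\mathbb F_\ell$, or certify that every point of $X$ is an eigenvector of $\sigma$.*

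*Proof.* Let $e_\ell$ be the Weil pairing. For $j=1,2$, the function $z_j(P)=e_\ell(P,\sigma^jP)$ lies in $B_X$. We first compute it.

For independent $P,Q$ we have $e_\ell(P,Q)=-f_P(Q)/f_Q(P)$, where $f_P$ is the normalized function with divisor $\ell(P)-\ell(0)$ [Mi]. Miller's algorithm builds $f_P$ in $O(\log\ell)$ operations from chords, tangents and verticals whose zeros lie in $\langle P\rangle$. Its case distinctions are the same for all points of order $\ell$. So we can compute all the values of these lines in $\tilde B_X$, with $Q=\sigma^jP$.

Take the norm to $B_X$ of the product of these values. Where the norm vanishes, $P$ and $Q$ are dependent and $z_j=1$. Elsewhere Miller's formula applies. A gcd and Chinese remaindering therefore give $z_j$.

If $z_1=1$, every point of $X$ is an eigenvector. Otherwise choose a coordinate form $\lambda$ on $B_X$ with $\lambda(z_1)\ne\lambda(1)$. Since $z_1^\ell=1$ and $\ell$ is prime, the sequence $s_i=\lambda(z_1^i)$ has least period $\ell$. By Cayley–Hamilton, $z_2=z_1^{\operatorname{tr}\sigma}$. Hence
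$$\lambda(z_2z_1^i)=s_{i+\operatorname{tr}\sigma}.$$
Compute both sequences for $0\le i<\ell$ by power projection. Exactly one cyclic shift matches them, and $\ell^2$ comparisons find it. ∎

### 3.2. Proof of Proposition 3 when $p\le4\ell$

We use the method of [KS]. The ring endomorphism $v\mapsto v^{p^i}$ of $\tilde B_{X_0}$ is determined by the images of $\omega$, $x$ and $y$. Given these images, it is cheap to apply. First transform each of the $O(\ell^2)$ coefficients by (K2) over $\mathbb F_p$, then substitute for $x$ and $y$.

The case $i=1$ is cheap by repeated squaring, because $p\le4\ell$. Composing $O(\log n)$ times gives $x^q$ and $y^q$, so $\pi$ is known on $X_0$. Lemma 4 now gives $t\bmod\ell$ or shows that $\pi$ is scalar on $E[\ell]$. In the latter case $t^2\equiv4q$.

### 3.3. Proof of Proposition 3 when $p>4\ell$

Write $E:y^2=f(x)=x^3+a_4x+a_6$, and put $\kappa=(\ell-1)/2$. For a line $C\subset E[\ell]$, let $C^*=(C\setminus\{0\})/\pm$. Let $h_C(W)=\prod_{P\in C^*}(W-x(P))$, and let $s_C$ be the sum of its roots.

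Vélu's formulas [Ve, BMSS] give an isogeny with kernel $C$,
$$\varphi_C(x,y)=(I_C(x),\,yI_C'(x)),\qquad I_C=\ell W-2s_C-2f'\frac{h_C'}{h_C}-4f\Big(\frac{h_C'}{h_C}\Big)'. \tag{2}$$
It pulls back $dx/y$ to $dx/y$. Its target is $y^2=x^3+(a_4-5a_C)x+(a_6-7b_C)$, where
$$a_C=\sum_{h_C(\xi)=0}2f'(\xi),\qquad b_C=\sum_{h_C(\xi)=0}\big(4f(\xi)+2\xi f'(\xi)\big).$$

The pair $(a_C,b_C)$ determines $C$. Indeed, if $C$ and $C'$ give the same pair, then $\varphi_C-\varphi_{C'}$ kills the invariant differential. Its degree is thus divisible by $p$. This degree is at most $4\ell<p$, so $\varphi_C=\varphi_{C'}$.

**Step 1: a coordinate on lines.** Sums over lines go back to Charlap, Coley and Robbins, and their computation by fast composition to [PS].

Let $\gamma$ generate $\mathbb F_\ell^*$. For $v\in B_{X_0}$, the sums $\Sigma_r=\sum_{i<r}v\circ[\gamma^i]$ satisfy
$$\Sigma_{r+r'}=\Sigma_r+\Sigma_{r'}\circ[\gamma^r]. \tag{3}$$
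So $\Sigma_\kappa$ costs $O(\log\ell)$ compositions. In particular, the functions $a(P)=a_{\langle P\rangle}$ and $b(P)=b_{\langle P\rangle}$ are cheap.

The trace form $\operatorname{Tr}v=\sum_{P\in X/\pm}v(P)$ on any $B_X$ is obtained by expanding $F_X'/F_X$ at infinity. One power projection therefore gives all the sums
$$\sum_Ca_C^ib_C^j=\kappa^{-1}\operatorname{Tr}(a^ib^j),\qquad 0\le i,j\le\ell+1.$$
These give the first $\ell+1$ power sums of the numbers $a_C+cb_C$, as polynomials in $c$. Evaluate them at $c=0,1,\dots,3\ell$ and apply Newton's identities. In $\tilde O(\ell^2)$ field operations we obtain all $3\ell+1$ polynomials
$$M_c(U)=\prod_C(U-a_C-cb_C).$$

Some $M_c$ has at least three simple roots. To see this, fix three lines. Each collides with each of the $\ell$ other lines for at most one value of $c$, which excludes at most $3\ell$ values.

Find such a $c$ by gcds and put $u=a+cb$. Let $M$ be the product of the simple linear factors of $M_c$ over $\bar k$. Its roots correspond bijectively, through $u$, to a $\pi$-stable set $\mathcal L$ of at least three lines.

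**Step 2: the only exponentiation.** Compute $\theta=U^q\bmod M$, in time $\tilde O(\ell n^2)$. For $C\in\mathcal L$ we have $u(\pi C)=\theta(u(C))$.

If $\theta=U$, then $\pi$ fixes three lines. It is then scalar, and $t^2\equiv4q$.

Otherwise divide $M$ by $\gcd(M,\theta-U)$, which removes the fixed lines from $\mathcal L$. Let $X$ be the set of nonzero points on the remaining lines. Compute $F_X=\gcd(F_{X_0},M(u))$ and put $B=B_X$. In $B$ compute
$$u_1=\theta(u)=u\circ\pi,\qquad u_2=\theta(u_1)=u\circ\pi^2.$$
For $P\in X$, the points $P$ and $\pi P$ are independent, and $\pi^2P=t\pi P-qP$. So $u_2=u$ if and only if $t\equiv0$, in which case we are done. Otherwise $C,\pi C,\pi^2C$ are distinct for every $C\in\mathcal L$. We assume this from now on.

**Step 3: interpolation on all lines at once.** Let $R=k[U]/(M)$. For $G\in R[W]$, write $G_C\in\bar k[W]$ for its specialization at $U=u(C)$. We claim that, given $v,w\in B$, one can cheaply compute $H^w,N^{v,w}\in R[W]$ such that, for all $C\in\mathcal L$,
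$$H^w_C=\prod_{P\in C^*}(W-w(P)),\qquad N^{v,w}_C=H_C^w\sum_{P\in C^*}\frac{v(P)}{W-w(P)}.$$

Define $m_j\in R$ by $m_j(C)=\sum_{P\in C^*}v(P)w(P)^j$. Then
$$\sum_{i\ge0}\operatorname{Tr}(vu^iw^j)\,U^{-i-1}=\sum_{C\in\mathcal L}\frac{m_j(C)}{U-u(C)}=\frac{m_jM'\bmod M}{M}.$$
So one power projection, with $i<\deg M$ and $j\le\kappa$, yields $m_0,\dots,m_\kappa$. The case $v=1$ gives $H^w$ by Newton's identities over $R$. Then $N^{v,w}$ is the polynomial part of $H^w\sum_j m_jW^{-j-1}$. These last computations take $\tilde O(\ell)$ operations in $R$, which proves the claim.

If $w$ is injective on $C^*$, then Lagrange's formula gives
$$v(Q)=\frac{N_C^{v,w}(w(Q))}{(H^w_C)'(w(Q))}\qquad(Q\in C^*). \tag{4}$$

Finally, let $G\in R[W]$ have degree $O(\ell)$ and let $j\in\{1,2\}$. The function $P\mapsto G_{\pi^j\langle P\rangle}(w(P))$ is the bivariate composition $G(u_j,w)$. It is cheap by Lemma 2.

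**Step 4: the map $\sigma=(t/q)\pi$.** Step 3 with $w=x$ gives all the $h_C$ as one element of $R[W]$. From (2) we get $I_C$ and $I_C'$ as quotients of elements of $R[W]$ of degree $O(\ell)$, with denominators $h_C^2$ and $h_C^3$. For $j=1,2$ we can therefore cheaply compute the following elements of $B$:
$$w_j(P)=I_{\pi^j\langle P\rangle}(x(P)),\qquad v_j(P)=I'_{\pi^j\langle P\rangle}(x(P)).$$
The denominators are units, because $P\notin\pi^j\langle P\rangle$. By construction,
$$\varphi_{\pi^j\langle P\rangle}(P)=\big(w_j(P),\,y(P)v_j(P)\big).$$
This point has odd order $\ell$, so $v_j$ is a unit. Also $\varphi_{\pi C}$ is injective on $C$, so $w_1$ is injective on each $C^*$.

The map $\sigma=(t/q)\pi$ is invertible, commutes with $\pi$ and preserves $X$. Let $P\in X$, $C=\langle P\rangle$ and $Q=\sigma P$. Then $\langle Q\rangle=\pi C$, and (1) gives $\varphi_{\pi^2C}(Q)=\varphi_{\pi^2C}(P)$. In coordinates,
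$$w_1(Q)=w_2(P),\qquad y(Q)v_1(Q)=y(P)v_2(P).$$
Applying (4) on the line $\pi C$, we obtain
$$x\circ\sigma=\frac{N^{x,w_1}(u_1,w_2)}{(\partial_WH^{w_1})(u_1,w_2)},\qquad y\circ\sigma=\frac{y\,v_2}{v_1\circ\sigma}.$$
The first right side involves only quantities already computed. Since $v_1$ is a polynomial in $x$, the function $v_1\circ\sigma$ then follows by one composition. Thus $\sigma$ is cheaply known on $X$.

**Step 5: the trace.** No point of $X$ is an eigenvector of $\sigma$. So Lemma 4 returns $\operatorname{tr}\sigma=t^2/q\bmod\ell$. Everything except the exponentiation in Step 2 was cheap. This proves Proposition 3. ∎

### 3.4. Proof of Theorem A

By Chebyshev's estimate, there is a set of odd primes $\ell\ne p$, all of size $O(n)$, whose product exceeds $4q$. Apply Proposition 3 to each, at total cost $O^*(n^4)$. Since $0\le t^2\le4q$, Chinese remaindering gives $t^2$, and hence $|t|$.

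If $t\ne0$, some prime $\ell$ in our set does not divide $t$, and $t\bmod\ell$ determines the sign. For this single prime, compute $\pi$ on $X_0$ by repeated squaring, in time $\tilde O(\ell^2n^2)$. Lemma 4 then gives $t\bmod\ell$ unless $\pi$ is scalar. If it is scalar, compare it with $[1],\dots,[\ell-1]$, in time $\tilde O(\ell^3n)$. Both costs are $\tilde O(n^4)$. ∎

## 4. Polynomial systems in almost linear time

We construct a Pham system of degree $O(d)$ inside the given ideal. The construction is by induction on the number of variables: inverting one element modulo a Pham system yields a Nullstellensatz identity in one more variable.

**Proposition 5.** *Fix $m$ and $s$. Let $f_1,\dots,f_s\in k[x_1,\dots,x_m]$ be forms of degree $d$, some possibly zero, with no common zero in $\mathbb P^{m-1}(\bar k)$. Put $e=m!\,(d+1)$. A Las Vegas algorithm finds, in expected time $O^*(d^{m-1}n)$, forms $a_{ij}$ of degree $e-d$ such that*
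$$x_i^e=\sum_ja_{ij}f_j\qquad(1\le i\le m).$$

*Proof.* For $m=1$, some $f_j$ is a nonzero multiple of $x_1^d$, and the result is clear. Let $m>1$. By symmetry it suffices to treat $i=m$.

The forms $f_j(x_1,\dots,x_{m-1},0)$ have no common projective zero. Put $e_0=(m-1)!\,(d+1)$. By induction we find forms $a^0_{ij}$ of degree $e_0-d$ with
$$x_i^{e_0}=\sum_ja^0_{ij}\,f_j(x_1,\dots,x_{m-1},0)\qquad(i<m).$$
Let $\hat f_j=f_j(x_1,\dots,x_{m-1},1)$. Then the polynomials $G_i=\sum_ja^0_{ij}\hat f_j$ form a Pham system of degree $e_0$ in $m-1$ variables. Let $B$ be its quotient algebra.

The system $G$ has at most $e_0^{m-1}$ zeros, and at each of them some $\hat f_j$ is nonzero. So a random combination $h=\sum c_j\hat f_j$ is w.h.p. a unit of $B$. Compute its reduced inverse $b$ as in §2, retrying on failure.

We have $\deg b\le(m-1)e_0\le e-d$. Lemma 1 gives $bh-1=\sum b_iG_i$ with $\deg b_i\le e-e_0$. Therefore
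$$1=\sum_j\Big(c_jb-\sum_ib_ia_{ij}^0\Big)\hat f_j .$$
Every coefficient in parentheses has degree at most $e-d$. Homogenizing in degree $e$ gives the identity for $x_m^e$.

There are boundedly many recursive calls, and all other steps cost $O^*(d^{m-1}n)$. ∎

**Proof of Theorem C.** Apply Proposition 5 to the degree-$d$ parts of the $f_j$. Choose random $c_{ij}\in k$ and put
$$G_i=\sum_j(a_{ij}+c_{ij})f_j .$$
Since $e>d$, this is a Pham system of degree $e$. Let $B$ be its quotient algebra, and let $Z$ be the set of simple solutions of $(f_j)$. Every point of $Z$ is a zero of $G$.

At $z\in Z$ we have $dG_i=\sum_j(a_{ij}(z)+c_{ij})\,df_j$, and the $df_j$ span the cotangent space. So w.h.p. every $z\in Z$ is a simple zero of $G$.

We extract the simple zeros by the generating-series method of [BSS]. Choose a random linear form $u$ in the variables. W.h.p. it separates the zeros of $G$. Choose a random $\lambda:B\to k$, and compute the minimal polynomial $\mu$ of $u$ as in §2. For $b\in\{1,x_1,\dots,x_m\}$, power projection gives $N_b\in k[T]$ with
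$$\sum_{i\ge0}\lambda(bu^i)\,T^{-i-1}=N_b/\mu .$$
W.h.p. $N_1$ is coprime to $\mu$.

Let $z$ be a simple zero of $G$. Then $B\otimes\bar k=\bar k\times B'$, where the first projection is evaluation at $z$, and $u-u(z)$ is a unit in $B'$. So $u(z)$ is a simple root of $\mu$. The residue of $N_b/\mu$ there is $\lambda((1,0))\,b(z)$. It follows that
$$z_i=(N_{x_i}/N_1)(u(z)).$$

Let $M$ be the product of the simple linear factors of $\mu$ over $\bar k$, and put $v_i=N_{x_i}/N_1\bmod M$. Using Lemma 2 and gcds, keep only the roots of $M$ at which $u(v)=T$, all $f_j(v)$ vanish, and some $m\times m$ Jacobian minor is nonzero. The result always parametrizes a subset of $Z$, and w.h.p. all of $Z$. Each step costs $O^*(d^mn)$. ∎

## 5. Torsion points of abelian varieties

A *model* of an abelian variety $A$ consists of the following data:

* equations for a closed embedding $A\subset\mathbb P^N$;
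* coordinates $(o_i)$ of the origin;
* forms $\Theta_{ij}$ of bidegree $(2,2)$ such that, for all geometric points $P,Q$ of $A$, the matrix $(\Theta_{ij}(P,Q))$ is a nonzero multiple of $\big(x_i(P+Q)\,x_j(P-Q)\big)$.

A nonzero column of this matrix gives $P+Q$, and a nonzero row gives $P-Q$. So a group operation over any extension field costs $O(1)$ field operations.

Models exist over every field. Take a symmetric very ample line bundle $L$ such that $\mathrm{Sym}^2H^0(L)\to H^0(L^2)$ is onto. The map $(P,Q)\mapsto(P+Q,P-Q)$ pulls $L\boxtimes L$ back to $L^2\boxtimes L^2$ [Mu, §3]. The Künneth formula then gives the $\Theta_{ij}$.

In Theorem B we may assume $S$ reduced. A model over a generic point of $S$ spreads out to an affine open neighbourhood. By Noetherian induction, $S$ is a finite union of locally closed affine pieces, each carrying a model. This finite list is part of the algorithm. From $s\in S(k)$ we thus obtain a model of $A=\mathcal A_s$ of bounded size, in $O(1)$ field operations.

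**Proposition 6.** *Let $\ell\ne p$ be prime. A Las Vegas algorithm finds, in expected time $O^*(\ell^{2g}n)$, linear coordinates in which $Z=A[\ell](\bar k)$ lies in the chart $x_0=1$, together with a parametrization of $Z$.*

*Proof.* **Coordinates.** Make a random linear change of coordinates. W.h.p. the following hold:

* $x_0,\dots,x_g$ have no common zero on $A$;
* $x_0$ vanishes nowhere on $Z$;
* $\nu=(x_0:\dots:x_g):A\to\mathbb P^g$ is injective on $Z$ and étale at each point of $Z$.

Indeed, each condition is implied by the nonvanishing of a nonzero polynomial of degree $\ell^{O(1)}$ in the matrix entries. For the first condition this is the Chow form of $A$.

The map $\nu$ is finite of bounded degree $\delta=\deg A$. It is flat because its source and target are smooth.

**Equations on $A$.** Fix $j_0$ with $o_{j_0}\ne0$. For each index $j$, define tuples of forms by $\Psi_1=(x_i)_i$ and
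$$\Psi_{2a}=(\Theta_{ij_0}(\Psi_a,\Psi_a))_i,\qquad \Psi_{2a+1}=(\Theta_{ij}(\Psi_{a+1},\Psi_a))_i .$$
On $A\cap\{x_j\ne0\}$, the tuple $\Psi_a$ has no common zero and represents $[a]$. By induction, $\deg\Psi_a\le4^r$ when $a\le2^r$. The recursion is a Montgomery ladder, so it evaluates $\Psi_\ell$ in $O(\log\ell)$ ring operations.

As $i$ and $j$ vary, consider the forms
$$x_j\,\big(o_{j_0}\Psi_{\ell,i}-o_i\Psi_{\ell,j_0}\big). \tag{5}$$
They have a common degree $d=O(\ell^2)$, and their common zero set on $A$ is $Z$. Since $[\ell]$ is étale, their differentials span the cotangent space of $A$ at every point of $Z$.

**Equations in $g$ variables.** Let $F_1,\dots,F_g$ be random linear combinations of the forms (5). Let $f_i=\mathrm{Nm}(F_i)$ be the norm along $\nu$. It is a form of degree $d\delta$ on $\mathbb P^g$, with zero set $\nu(A\cap\{F_i=0\})$. On the chart $x_0=1$, also define $r_0,\dots,r_N\in k[x_1,\dots,x_g]$ by
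$$\mathrm{Nm}(F_1+\epsilon x_j)=f_1+\epsilon r_j\pmod{\epsilon^2}.$$

These polynomials can be computed in $\tilde O(d^g)$ field operations, as follows. An elimination of bounded size gives the matrices $D^{-1}\mathsf M_j$ of multiplication by $x_j$ in $k(A)$ over $k(x_1,\dots,x_g)$. Here $D$ and the entries of $\mathsf M_j$ are polynomials of bounded degree. Run the ladder on the commuting matrices $\mathsf M_0,\dots,\mathsf M_N$. All entries that occur have degree $O(d)$, and
$$\det\big(F_i(\mathsf M)+\epsilon D^{d-1}\mathsf M_j\big)=D^{d\delta}\,\mathrm{Nm}(F_i+\epsilon x_j).$$
The products and the exact division are done by Kronecker substitution.

**No zeros at infinity.** Let $Y_i=\{x_0=f_1=\dots=f_i=0\}\subset\mathbb P^g$, so that $\dim Y_0=g-1$. By Bézout's inequality, $Y_{i-1}$ has at most $(d\delta)^{i-1}$ irreducible components. Pick a point on each. The fibres of $\nu$ over these points avoid $Z$, so w.h.p. $F_i$ vanishes nowhere on them. Hence $\dim Y_i<\dim Y_{i-1}$, and $Y_g$ is empty. So Theorem C applies to $f_1,\dots,f_g$.

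**Torsion points give simple zeros.** Let $P\in Z$ and $z=\nu(P)$, and let $\hat{\mathcal O}$ be the completed local ring of $\mathbb P^g_{\bar k}$ at $z$. Since $\nu$ is étale at $P$,
$$\nu_*\mathcal O_A\otimes\hat{\mathcal O}=\hat{\mathcal O}\times\mathcal R,$$
where the first factor corresponds to $P$. The other points of the fibre are not in $Z$, so w.h.p. each $F_i$ is a unit in $\mathcal R$. Then $f_i$ equals a unit times the germ of $F_i$ at $P$. W.h.p. the $dF_i(P)$ are independent, so $z$ is a simple zero of $(f_i)$.

The same decomposition shows that $r_j(z)=x_j(P)\,r_0(z)$, where $r_0(z)=\mathrm{Nm}_{\mathcal R}(F_1)(z)\ne0$.

**Conclusion.** Theorem C gives, w.h.p., a parametrization of a set containing $\nu(Z)$. Evaluate the $r_j$ on it by Lemma 2, and discard the roots where $r_0=0$. Append the coordinates $r_j/r_0$ for $j>g$. Discard the roots where the equations of $A$ or the forms (5) do not vanish.

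What remains always parametrizes a subset of $Z$. Accept it if it has $\ell^{2g}$ points. Restart if it does not, or if the trial exceeds a suitable multiple of its expected running time. A trial costs $O^*(d^gn)=O^*(\ell^{2g}n)$. ∎

## 6. Point counting in dimension $g\ge2$

We recall some standard facts [Ta]. The Frobenius $\pi$ of $A$ is semisimple in $\mathrm{End}(A)\otimes\mathbb Q$. Its characteristic polynomial is
$$\chi(X)=X^gh(X+q/X),$$
where $h\in\mathbb Z[X]$ is monic of degree $g$, with all roots in $[-2\sqrt q,2\sqrt q]$. The endomorphism $\beta=\pi+q\pi^{-1}$ has characteristic polynomial $h^2$. Its minimal polynomial $\mu$ is the squarefree part of $h$.

Let $\ell>2g$ be a prime different from $p$, and put $V=A[\ell](\bar k)$.

**Lemma 7.** *Every orbit of $\pi$ on the lines of $V$ has length at most $2(\ell+1)^g$.*

*Proof.* It suffices to show that $\rho=\pi^2/q$ has order at most $(\ell+1)^g$ on $V$. Its eigenvalues are the numbers $\eta=\alpha^2/q$, where $b=\alpha+q/\alpha$ is a root of $h\bmod\ell$. They satisfy $\eta+\eta^{-1}=b^2/q-2$.

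Suppose $b$ is a root of an irreducible factor of degree $r$. Then $\eta^{\ell^r}=\eta^{\pm1}$. All eigenvalues arising from this factor are conjugate to $\eta^{\pm1}$. So they share one order, which is at most $\ell^r+1\le(\ell+1)^r$.

Let $g'$ be the sum of the degrees of the distinct irreducible factors for which $\eta\ne1$. The semisimple part of $\rho$ then has order at most $(\ell+1)^{g'}$.

If $g'=g$, then $h\bmod\ell$ is squarefree and $\alpha\ne q/\alpha$ for all $\alpha$. So $\chi\bmod\ell$ is squarefree and $\rho$ is semisimple. If $g'<g$, we use that the unipotent part has order dividing $\ell$, because $\ell>2g$. The bound follows in both cases. ∎

**Lemma 8.** *Let $H\in k[U]$ be squarefree of degree $D\le\ell^{2g}$. Suppose the degree of each irreducible factor divides $\#\mathrm{GL}_{2g}(\mathbb F_\ell)$. Then $H$ can be factored in expected time $\ell^{o(1)}\,O^*(Dn^2)$.*

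*Proof.* Compute $U^q\bmod H$. The integer $\#\mathrm{GL}_{2g}(\mathbb F_\ell)=\ell^{O(1)}$ has $\ell^{o(1)}$ divisors. For each divisor $r\le D$, in increasing order, compute $U^{q^r}\bmod H$ by $O(\log\ell)$ compositions. A gcd with $U^{q^r}-U$ splits off the remaining factors of degree $r$. Finish with (K3). ∎

**Proposition 9.** *A Las Vegas algorithm computes the minimal polynomial $\mu_\ell$ of $\beta$ on $V$ in expected time $O^*(\ell^{2g}n+\ell^{2g-1}n^2)$.*

*Proof.* Parametrize $V\setminus\{0\}$ by Proposition 6, with polynomial $M$ and linear form $u$. Put $B=k[T]/(M)$.

**Step 1: the lines.** For random $c\in k$, compute the element
$$w(P)=\prod_{a\in\mathbb F_\ell^*}\big(c-u(aP)\big)$$
of $B$. This takes one ladder and $O(\log\ell)$ compositions, by the multiplicative version of (3).

The function $w$ is constant on each line. Distinct lines give distinct polynomials in $c$, so w.h.p. $w$ separates the lines. Compute its minimal polynomial $H$, and retry until $\deg H=(\ell^{2g}-1)/(\ell-1)$. The irreducible factors of $H$ then correspond to the orbits of $\pi$ on lines. Factor $H$ by Lemma 8.

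**Step 2: a small spanning set.** Multiply factors of $H$ until the degree of the product $H_1$ first reaches $\ell^{2g-1}/(\ell-1)$. Then $M_1=\gcd(M,H_1(w))$ describes a $\pi$-stable set $Y$ of nonzero points. By Lemma 7, and since $g\ge2$,
$$\ell^{2g-1}\le\#Y\le\ell^{2g-1}+2(\ell+1)^{g+1}=O(\ell^{2g-1}).$$
A proper subspace of $V$ has fewer than $\ell^{2g-1}$ nonzero points, so $Y$ spans $V$.

**Step 3: Frobenius on $Y$.** Factor $M_1$ by Lemma 8 and reduce the parametrization modulo the factors. For each orbit in $Y$ we obtain a representative $P\in A(K)$, where $[K:k]$ is the length of the orbit. By Lemma 7, $[K:k]=O(\ell^{g+1})$. Compute
$$Q_i=\pi^{g-i}(\pi^2+q)^iP=\pi^g\beta^iP\qquad(0\le i\le g).$$
Over all orbits this costs $\tilde O(\#Y\cdot n^2)$. A polynomial $\sum_{i\le g}c_iX^i$ evaluated at $\beta$ kills $P$, and hence its whole orbit, exactly when $\sum c_iQ_i=0$.

**Step 4: the annihilator.** Start with the candidate polynomial $1$ and go through the orbits. For each, test with $O(\log\ell)$ group operations whether the candidate kills $P$. If it does not, compute the monic annihilator of $P$, and replace the candidate by the least common multiple of the two.

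The candidate always divides $\mu_\ell$, which has degree at most $g$. So there are at most $g$ replacements. The final candidate is $\mu_\ell$, because $Y$ spans $V$.

To compute an annihilator, look for the least $r\le g$ admitting a relation $Q_r+\sum_{i<r}c_iQ_i=0$. Split the unknowns $c_i\in\mathbb F_\ell$ into two halves. List the possible partial sums in normalized coordinates, and sort the two lists to find a match. Each list has at most $\ell^{\lceil g/2\rceil}$ entries, so the cost is
$$\tilde O\big(\ell^{\lceil g/2\rceil+g+1}\,n\big).$$
For $g\ge2$ we have $\lceil g/2\rceil+g+1\le2g$, so this is within the stated bound. ∎

**Proof of Theorem B.** The polynomial $\mu_\ell$ divides $\mu\bmod\ell$ and has the same roots. So the two are equal whenever $\ell\nmid\operatorname{disc}\mu$.

The discriminant of $\mu$ is nonzero, and both it and the coefficients of $\mu$ are at most $q^{O(1)}$ in absolute value. Hence there is a constant $C$, depending only on $g$, with the following property. The primes $2g<\ell\le Cn$ not dividing $p\operatorname{disc}\mu$ have product greater than twice the bound on the coefficients.

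Compute $\mu_\ell$ for all primes $2g<\ell\le Cn$ other than $p$. By Proposition 9 this costs $O^*(n^{2g+2})$. The largest degree that occurs is $\deg\mu$, and every $\mu_\ell$ of that degree equals $\mu\bmod\ell$. Chinese remaindering gives $\mu$.

Factor $\mu=\prod h_i$ over $\mathbb Z$. Its degree is bounded, so this takes time $O(n^3)$ [LLL]. We have $h=\prod h_i^{e_i}$, and it remains to find the exponents.

Choose one prime $\ell$ from our list that does not divide $\operatorname{disc}\mu$. Then $\beta$ is semisimple on $V$ and the $h_i$ are pairwise coprime modulo $\ell$. Therefore
$$\#\ker\big(h_i(\beta)\mid V\big)=\ell^{\,2e_i\deg h_i}.$$
For this single prime, run Step 3 on all of $V\setminus\{0\}$. Test each $h_i(\beta)$ on each orbit and add up the orbit lengths to obtain the sizes of the kernels. This costs $O^*(\ell^{2g}n^2)=O^*(n^{2g+2})$.

We now know $h$, and hence $\chi$. Every randomized step was verified, so the output is always correct. ∎
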